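\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\title[Hyperbolic manifolds without universally tight contact structures]{Hyperbolic 3-manifolds with no universally tight contact structure of either sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{{\mathbb{R}}}
\def\Q{{\mathbb{Q}}}
\def\Z{{\mathbb{Z}}}
\newcommand\tX{\widetilde X}
\newcommand\tY{\widetilde Y}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We exhibit infinitely many closed hyperbolic 3-manifolds which carry no universally tight contact structure for either orientation. They do carry tight contact structures of both signs, but each of these becomes overtwisted in a finite cover. In particular, every Reeb flow on one of these manifolds has a contractible periodic orbit. The examples are Dehn fillings of a once-punctured torus bundle. The main new construction is an overtwisted disk in the universal cover of a rational open book whose pseudo-Anosov monodromy twists to the right by a single prong.
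\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

It is a well-known open problem to decide which hyperbolic 3-manifolds carry tight contact structures \cite[Problem 2.3]{CHsurvey}. The tight structures most closely tied to the topology of a manifold are the \emph{universally tight} ones, which remain tight in the universal cover. These exist on every closed, oriented, irreducible 3-manifold which has positive first Betti number \cite{Gabai,ET} or is toroidal \cite{Colin,HKMconvex}.

On hyperbolic rational homology spheres there are two main sources of universally tight structures. One is taut foliations. The other is open books whose pseudo-Anosov monodromy twists to the right by at least two prongs at each boundary component \cite{CH}. Baldwin and Etnyre used the second source to build hyperbolic, universally tight contact manifolds which are not weakly fillable, and so do not come from taut foliations \cite{BE}. Its extension to rational open books even applies to some hyperbolic L-spaces \cite{BSZ}. This source is sensitive to orientation, so the basic existence question is the following.

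\begin{question}\label{ques:main}
Does every closed, orientable, hyperbolic 3-manifold carry a universally tight contact structure for at least one of its orientations?
\end{question}

We show that the answer is negative.

\begin{theorem}\label{thm:main}
There are infinitely many closed, orientable, hyperbolic 3-manifolds which carry no universally tight contact structure, positive or negative.
\end{theorem}

\subsection{The Examples and the Main Theorem}

Let $X$ be the once-punctured torus bundle with monodromy
\[
\Phi=-\begin{pmatrix}2&1\\1&1\end{pmatrix},
\]
also known as the figure-eight sister. The closed orbits of the suspension flow on $\partial X$ determine the \emph{degeneracy slope}. For each odd $p>0$, there are two slopes which meet the degeneracy slope once and the boundary of a fiber $p$ times. The two corresponding Dehn fillings differ only in orientation, and we call the underlying manifold $M_p$. It can also be described as $(5,\frac{2p}{p-1})$-surgery on the Whitehead link. The precise form of Theorem \ref{thm:main} is as follows.

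\begin{theorem}\label{thm:precise}
For every sufficiently large odd $p$, the manifold $M_p$ is hyperbolic and $|H_1(M_p;\Z)|=5p$. It carries tight contact structures of both signs, and every contact structure on it, of either sign, is overtwisted in some finite cover.
\end{theorem}

Since $H^1(M_p;\Z/2)=0$, every contact structure on $M_p$ is co-orientable, so the theorem involves no co-orientability convention.

The choice of slopes is essential. If a slope other than that of the fiber meets the degeneracy slope at least twice, then the filled manifold has a pseudo-Anosov flow with a positive or negative Birkhoff section. The construction in \cite{BSZ} then gives a universally tight structure of one sign.

The proof has three steps. Starting from a universally tight structure on $M_p$, we first thicken a neighborhood of the core of the filling until its boundary has a particular slope. We then show that the contact structure on the complement is the standard one, whose Reeb flow is the suspension flow. Finally, we find an overtwisted disk in the universal cover.

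The last step depends on the orientation. For one orientation, the fibers of $X$ are the pages of a rational open book which twists to the left, and the disk meets one lift of the core. For the other, the monodromy twists to the right by one prong. In that case the disk meets two different lifts of the core, and it is made of two meridian disks and a pair of pants.

\subsection{Reeb Flows and Open Books}

Hofer proved that every Reeb flow of a closed overtwisted contact 3-manifold has a contractible periodic orbit \cite{Hofer}. Applying this in a finite cover gives the following.

\begin{corollary}\label{cor:reeb}
For large odd $p$, the Reeb flow of every contact form on $M_p$, positive or negative, has a contractible periodic orbit.
\end{corollary}

Our examples also show that Colin and Honda's two-prong hypothesis, on which the examples in \cite{BE} rely, is sharp for hyperbolic manifolds with connected binding. Let $D_a$ and $D_b$ be the positive Dehn twists along dual curves in a torus with one boundary component.

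\begin{corollary}\label{cor:openbook}
The open book with monodromy $(D_aD_b)^3(D_aD_b^{-1})^p$ is pseudo-Anosov, with two boundary prongs and fractional Dehn twist coefficient $1/2$. For large odd $p$, it supports a tight but virtually overtwisted contact structure on a hyperbolic manifold.
\end{corollary}

Our argument gives no explicit bound on $p$, and it says nothing about the Weeks manifold $M_5$.

\begin{question}
Does the Weeks manifold carry a universally tight contact structure?
\end{question}

\subsection{Earlier Work}

Hyperbolic manifolds without Reebless foliations were found by Roberts, Shareshian and Stein \cite{RSS}, and ones without essential laminations by Fenley \cite{Fenley}. Both families are fillings of punctured torus bundles with negative trace, and Fenley's slopes also meet the degeneracy slope once. Etg\"u found tight contact structures on Fenley's examples \cite{Etgu}. Hyperbolic manifolds with no fillable contact structure for a given orientation appear in \cite{KT,LL}. We know of no earlier example with the property in Theorem \ref{thm:main}.

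Thickening a solid torus by studying dividing sets on a punctured torus is a method of Etnyre and Honda \cite{EH}. It was developed by Conway and Min \cite{CM} and by Min and Nonino \cite{MN}, who classify the tight structures on many hyperbolic fillings and show that many of them are virtually overtwisted. Our removal of closed dividing curves follows \cite{HKMfibered,EV}. The edge paths in Subsection \ref{ssec:heavy} are those of Floyd and Hatcher \cite{FH}, and the pair of pants in Section \ref{sec:disks} is a version of Fried's \cite{Fried}. Trading area for holonomy to produce overtwisted disks in a cover is an idea we take from Giroux's work on circle bundles \cite{Gi01}.

\subsection*{Organization}
Section \ref{sec:prelim} collects the facts about bypasses that we need. Section \ref{sec:examples} describes the examples and their universal covers. The three steps above occupy Sections \ref{sec:thicken}, \ref{sec:normal} and \ref{sec:disks}. The proofs of Theorem \ref{thm:precise} and Corollary \ref{cor:openbook} are completed in Subsection \ref{ssec:proofs}.

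\section{Preliminaries}
\label{sec:prelim}

From now on, contact structures are positive and co-oriented. We assume familiarity with convex surfaces as in \cite{Gi91,Honda1}. Let $S$ be a convex surface with Legendrian boundary and dividing set $\Gamma$. A \emph{region} is a component of $S-\Gamma$, and a \emph{corner} is a component of $\partial S-\Gamma$. Regions and corners have signs.

\subsection{The Bypass Move}

An attaching arc $\delta$ meets $\Gamma$ in its two endpoints and in a middle point, which cuts it into two \emph{halves}. Draw $\delta$ horizontally, and draw the three strands $A,B,C$ of $\Gamma$ which it meets vertically, from left to right. A bypass attached from above, that is, from the side facing the reader, joins the upper ends of $A$ and $B$, the lower ends of $B$ and $C$, and the lower end of $A$ to the upper end of $C$. A bypass from below has the mirror image effect.

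Thus each half of $\delta$ cuts the region it crosses and closes off one side, which we call its \emph{capped side}. As we travel along the half toward the middle point, the capped side is on the left for a bypass from above, and on the right for a bypass from below. The following consequences are immediate.

\begin{itemize}
\item[{\bf (M)}] If $\delta$ meets three different components of $\Gamma$, at most one of which is an arc, then the bypass merges them into one.
\item[{\bf (P)}] Suppose a half of $\delta$ joins two different arcs, its capped side is a disk with a single corner, and the remaining endpoint of $\delta$ is not on the boundary of this disk. Then the new dividing set has a boundary-parallel arc.
\end{itemize}

\subsection{Finding Bypasses}

We will use these standard tools in tight contact manifolds.

\begin{itemize}
\item[{\bf (S)}] \emph{Sliding} \cite{Honda2}. The existence of a bypass depends only on the isotopy class of $\delta$ among attaching arcs.
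\item[{\bf (R)}] \emph{Rotation} \cite{HKMpin}. Suppose there is a bypass along $\delta$. Let $\delta'$ be an attaching arc disjoint from $\delta$, one half of which is a parallel copy of a half of $\delta$, pushed to its capped side. Then there is a bypass along $\delta'$ from the same side of $S$. (After the first bypass is attached, $\delta'$ is a trivial attaching arc.)
\item[{\bf (I)}] \emph{Imbalance} \cite{Honda1}. Suppose $S\times[0,1]$ has convex ends, and a non-separating curve $c\subset S$ meets the dividing set efficiently on both ends, in more points at one end than at the other. Then that end has a bypass inside $S\times[0,1]$ attached along an arc of $c$.
\item[{\bf (D)}] \emph{Discretization} \cite{Gi00,Honda2}. A contact structure on $S\times[0,1]$ which has convex ends, and is vertically invariant near $\partial S\times[0,1]$, is a finite stack of bypass attachments.
\item[{\bf (E)}] \emph{Edge rounding} \cite{Honda1}. When an edge on the boundary of a contact manifold is rounded, each dividing curve arriving at the edge turns right, as seen from outside, to join the next dividing curve on the other face.
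\end{itemize}

\section{Our examples}
\label{sec:examples}

\subsection{Slopes}

Let $\Sigma$ be the torus $\R^2/\Z^2$ with the origin replaced by its circle of directions. Set
\[
X=(\Sigma\times\R)\big/(z,h)\sim(\Phi z,h-1),
\]
oriented by the standard orientation of $\R^2$ followed by the \emph{height} $h$. The deck transformation which raises height by one acts on $\Sigma$ by $\Psi=\Phi^{-1}$. The \emph{flow} is the one generated by $\partial_h$.

A loop in $\partial X$ based at an eigendirection lifts to a path in $\partial\Sigma\times\R$ which rises by some $n\in\Z$ and turns counterclockwise through some angle $k\pi$. The eigenvalues of $\Phi$ are negative, so this gives an identification
\[
H_1(\partial X;\Z)=\{(k,n)\in\Z^2: k\equiv n \bmod 2\}.
\]
We call $k/n$ the \emph{slope} of the class $(k,n)$. The boundary of a fiber is $(2,0)$, of slope $\infty$, and a closed flow line is $(0,2)$, of slope $0$. The geometric intersection number of two classes is $\Delta=|kn'-k'n|/2$.

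Let $Y_r$ be the Dehn filling of $X$ along the slope $r$. The matrix $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ commutes with $\Phi$ and has determinant $-1$. It induces an orientation-reversing diffeomorphism of $X$ which negates slopes, so $Y_{-r}=-Y_r$. The two orientations of $M_p$ are $Y_{1/p}$ and $Y_{-1/p}$.

For the rest of the paper, $p$ is a large odd integer, $r=\pm1/p$, and $Y=Y_r$. The word \emph{bounded} means bounded independently of $p$ and of the contact structure under discussion.

\subsection{Long Fillings}

Let $\tX$ and $\tY$ be the universal covers, and let $q:\tX\to\tY$ lift the inclusion. Give $\tX$ a metric lifted from $X$. A \emph{tube} is a component of the preimage in $\tY$ of the filling solid torus. Each boundary plane $P$ of $\tX$ maps onto the boundary of a tube. The stabilizer of $P$ is $H_1(\partial X;\Z)$, and we write $\mu_P$ for its element $(\pm1,p)$ of slope $r$.

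\begin{lemma}\label{lem:long}
Fix $R>0$ and distinct boundary planes $P,P'$. For all large $p$, the manifold $Y$ is hyperbolic, the core of the filling has infinite order, and the following hold.
\begin{enumerate}
\item The map $q$ is injective on balls of radius $R$. Distinct boundary planes within distance $R$ of each other map to different tubes.
\item Let $z\neq z'$ be points within $R$ of $P\cup P'$, with heights at most $p/2+R$ in absolute value. If $q(z)=q(z')$, then both points are within $R$ of the same plane $Q\in\{P,P'\}$, and $z'=\mu_Q^{\pm1}z$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Thurston's Dehn surgery theorem \cite{Thurston,BP}, the manifolds $Y$ are hyperbolic and converge geometrically to the interior of $X$. We may take the filling torus to be a Margulis tube about a closed geodesic, with complement uniformly bi-Lipschitz to $X$. Then the tubes are convex subsets of $\mathbb H^3$, their radii tend to infinity, and the distances between them are bounded below. Convergence also gives injectivity of $q$ on balls of any fixed radius.

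Two points on the boundary of a tube which are at bounded distance in $\mathbb H^3$ are at bounded distance in that boundary. So a path of bounded length between two planes that map to the same tube can be completed to a loop of bounded length in $q(\tX)$. This loop lifts to a loop in $\tX$, so the planes coincide. This proves (1).

For (2), write $z'=gz$ with $g\in\ker(\pi_1X\to\pi_1Y)$. Suppose first that both points are near the same plane $Q$. Then $gQ=Q$ by (1), applied with a larger radius. So $g$ is a power of $\mu_Q$, and comparing heights gives $g=\mu_Q^{\pm1}$.

Suppose instead that $z$ is near $P$ and $z'$ is near $P'$. In $\mathbb H^3$, the points within bounded distance of two convex sets that are a definite distance apart form a set of bounded diameter. Hence $q(z)=q(z_1)$ for some $z_1$ in a fixed compact subset of $\tX$. By the previous argument with a larger radius, $z_1$ differs from $z$ by a power of $\mu_P$ and from $z'$ by a power of $\mu_{P'}$. Comparing heights gives $z=z_1=z'$, a contradiction.
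\end{proof}

\subsection{Core Tori and Fibers}

Let $\xi$ be a tight contact structure on $Y$. A \emph{core torus} is a solid torus $V$ with convex boundary which is isotopic to the filling torus. Its \emph{slope} is that of its dividing curves. After an isotopy, we identify its complement with $X$.

Slopes increase as one moves away from the core, as one sees in the model $dh+\varrho\,d\theta$. By the classification of tight solid tori \cite{Gi00,Honda1}, the slope $s$ of $V$ is not $r$, and $V$ contains core tori with two dividing curves of every slope in the interval of $\R\cup\{\infty\}$ running upward from $r$ to $s$, including $s$.

Suppose that $\partial V$ has two dividing curves, of class $(k,n)$ with $n\geq1$. By a \emph{fiber} we now mean a convex surface in $X$, isotopic to $\Sigma$, whose boundary is a Legendrian ruling curve. Its dividing set $\Gamma$ has $n$ arcs.

An essential arc or non-peripheral closed curve in $\Sigma$ has a \emph{direction} in $\Q P^1$. Two directions $a,b$ are \emph{neighbors} if $|a\wedge b|=1$, that is, if they span an edge of the Farey graph. The essential arcs of $\Gamma$ have at most three directions, which are pairwise neighbors. If there are at least two, then all regions are disks.

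Write $\iota(\Gamma,c)$ for the geometric intersection number of $\Gamma$ with the straight closed curve of direction $c$. Cutting $X$ along a fiber gives a handlebody $H=\Sigma\times[0,1]$, with $\Gamma$ on the bottom and $\Psi\Gamma$ on the top. If $\Gamma$ has a component which is not parallel into $\partial\Sigma$, then
\begin{equation}\label{eq:imbalance}
\iota(\Gamma,c)>\iota(\Psi\Gamma,c)>0
\end{equation}
for all $c$ close to the attracting direction of $\Psi$. By {\bf (I)}, such a fiber has a bypass from above along a straight curve.

The next lemma is one of the two ways in which we use the universal cover.

\begin{lemma}\label{lem:bad}
Let $V$ have two dividing curves of slope $s$, where $\Delta(r,s)\geq2$. One of the two signs, which we call \emph{bad}, has the following property. Let $F\subset\tY$ be obtained from a lift of a fiber by attaching finitely many bypasses in its interior. If $F$ has a disk region of the bad sign whose corners lie on distinct tubes, then $\tY$ is overtwisted.
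\end{lemma}

\begin{proof}
A convex meridian disk of $V$ has $\Delta(r,s)\geq2$ dividing arcs. An outermost one gives a bypass inside $V$, whose middle point lies on one of the two dividing curves $\gamma$ of $\partial V$. The dividing set on the boundary of a tube consists of $2\Delta(r,s)\geq4$ lines, and the deck group acts transitively on the lifts of $\gamma$. By {\bf (S)}, every arc which meets three consecutive lines, the middle one a lift of $\gamma$, has a bypass inside the tube.

Each corner of a fiber contains one point of the dividing set of $\partial V$, and the corners that meet $\gamma$ all have the same sign. Call this sign bad. At each corner of the given region, extend $F$ by the bypass half-disk in the corresponding tube. These half-disks are disjoint because the tubes are distinct, and the dividing arc of each one joins the two ends of its corner. The extended surface has a dividing curve which bounds a disk, and it has other dividing curves. By Giroux's criterion, its neighborhood is overtwisted.
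\end{proof}

\section{Thickening the core}
\label{sec:thicken}

\begin{proposition}\label{prop:thicken}
If $p$ is large and $\xi$ is universally tight, then there is a core torus of slope $1$.
\end{proposition}

Suppose not. Then every core torus has slope in $(r,1)$. Choose $V$ so that its dividing set meets the boundary of a fiber as few times as possible. Then $\partial V$ has two dividing curves, of class $(k,n)$ and slope $s=k/n$. We have $n\geq2$, because $n=1$ would make $s$ an odd integer. An outermost boundary-parallel arc on a fiber would give a bypass for $V$ which decreases $n$. Therefore
\begin{equation}\label{eq:noparallel}
\text{no fiber has a boundary-parallel dividing arc.}
\end{equation}

Apply {\bf (D)} to $H$, and lift the result to $\Sigma\times\R$. We obtain dividing sets $\Gamma_i$, for $i\in\Z$, on an increasing sequence of fibers. Each is obtained from the previous one by a bypass, and the deck transformation carries $\Gamma_i$ to $\Gamma_{i+N}$ for some fixed $N$.

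\subsection{Reduction to Slopes Adjacent to the Meridian}

\begin{lemma}\label{lem:n3}
We have $n\geq3$.
\end{lemma}

\begin{proof}
Suppose $n=2$. The two arcs on any fiber are parallel, since otherwise their complement would be connected. Choose a fiber with as few closed dividing curves as possible, and consider a bypass given by \eqref{eq:imbalance}.

If there are closed curves, their number is even, so the attaching arc meets three different components. If both arcs are among these, then one half crosses the bigon between them, and {\bf (P)} contradicts \eqref{eq:noparallel}. Otherwise {\bf (M)} reduces the number of closed curves.

So there are no closed curves. One half of the attaching arc crosses the bigon, from an endpoint on an arc $A$ to the middle point on an arc $B$. The other half crosses the annular region. By {\bf (R)}, we may push the first half slightly to its capped side, and reroute the second half through the annulus so that it ends on the part of $A$ which is not capped. Now {\bf (P)} contradicts \eqref{eq:noparallel}.
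\end{proof}

\begin{lemma}\label{lem:adjacent}
We have $\Delta(r,s)=1$.
\end{lemma}

\begin{proof}
Consecutive dividing sets agree outside a disk, so they can be isotoped to meet in at most nine points. Arcs of directions $a$ and $a'$ meet at least $|a\wedge a'|-1$ times. Hence $|a\wedge a'|\leq10$ whenever $a$ occurs in $\Gamma_i$ and $a'$ occurs in $\Gamma_{i+1}$.

The directions $(1,0)$ and $(0,1)$ cut $\R P^1$ into two open intervals, each containing one fixed point of $\Psi$. Let $I$ be the one containing the attracting point. There is an $i$ such that $\Gamma_i$ has no direction in $I$, while $\Gamma_{i+1}$ has a direction $a'\in I$. For every direction $a=(a_1,a_2)$ of $\Gamma_i$, we then have
\[
|a_1|+|a_2|\leq|a\wedge a'|\leq10.
\]

Since $n\geq3$, this fiber has disk regions of both signs. Indeed, either all its regions are disks, or it has three parallel arcs and hence two adjacent bigons. Any two corners of a disk region are joined by an essential arc of bounded length. By Lemma \ref{lem:long}(1), the corners of a lift of the region lie on distinct tubes. If $\Delta(r,s)\geq2$, then Lemma \ref{lem:bad} contradicts universal tightness.
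\end{proof}

\subsection{Fibers with Many Arcs}
\label{ssec:heavy}

\begin{lemma}\label{lem:heavy}
If $n\geq18$, then $2k\equiv\pm1\pmod n$.
\end{lemma}

\begin{proof}
Label the endpoints of the arcs of $\Gamma_0$ consecutively by $\Z/2n$, and carry the labels to every $\Gamma_i$ along the dividing curves of $\partial V$. The deck transformation shifts the labels by an amount congruent to $\pm k$ modulo $n$.

If the direction $a$ occurs in $\Gamma_i$, let $\sigma_i(a)\in\Z/n$ be the sum of the two labels on an arc of direction $a$. Parallel arcs give the same sum. Then
\begin{equation}\label{eq:shift}
\sigma_N(\Psi a)-\sigma_0(a)=\pm2k .
\end{equation}

Suppose three directions $a,b,c$ occur, in this cyclic order, with $w_a,w_b,w_c$ arcs. Start the labels at the first endpoint of direction $a$. Then $\sigma(a)=w_a+1$ and $\sigma(b)=2w_a+w_b+1$, so
\begin{equation}\label{eq:third}
\sigma(b)-\sigma(a)=-w_c .
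\end{equation}

Call a direction \emph{large} in $\Gamma_i$ if it has at least three arcs.

\medskip\noindent\emph{Step 1: fibers with two large directions.}
Suppose $\Gamma_i$ has two large directions, and consider a bypass along a straight curve $c$. At least one such bypass exists, by \eqref{eq:imbalance}.

If a half of the attaching arc crosses a bigon, then the attaching arc meets three different arcs, and {\bf (P)} contradicts \eqref{eq:noparallel}. So the middle point lies on an arc which is the only one in its direction $b$. The two halves lie in the triangles on either side of this arc. These triangles form a quadrilateral whose sides are four different arcs, with opposite sides having the same large direction.

In each triangle, the attaching arc ends on one of two sides. For exactly one of these the capped side has a single corner, which {\bf (P)} forbids. The half-turn of the quadrilateral shows that the two permitted sides are opposite. Let $x$ be their direction for a bypass from above. For a bypass from below, the permitted sides have the other large direction $y$.

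Let $\bar b$ be the second common neighbor of $x$ and $y$. The directions $b$ and $\bar b$ cut $\R P^1$ into open intervals $I^-\ni x$ and $I^+\ni y$. A straight line which crosses the quadrilateral between the sides of direction $x$ has its direction in $I^+$, and symmetrically for $y$ and $I^-$. By {\bf (I)}, we conclude the following for $0<|j-i|\leq N$:
\begin{equation}\label{eq:barrier}
\iota(\Gamma_j,c)<\iota(\Gamma_i,c)\quad\Longrightarrow\quad
c\in I^+\text{ if }j>i,\qquad c\in I^-\text{ if }j<i .
\end{equation}

We say that $\Gamma_i$ \emph{lies on the edge} $x\to y$. The orientation of this edge is determined by $b$. We record three facts. First, $\sigma_i(y)-\sigma_i(x)=\pm1$ by \eqref{eq:third}, with a sign determined by the edge and $b$. Second, $y$ is the only neighbor of $x$ in $I^+$, and $x$ is the only neighbor of $y$ in $I^-$. Third, counting intersections gives
\begin{equation}\label{eq:counts}
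\begin{gathered}
\iota(\Gamma_i,x),\ \iota(\Gamma_i,y)\leq n-3,\qquad
\iota(\Gamma_i,c)\geq n-1\ \text{ for }c\neq x,y,\\
\iota(\Gamma_i,b)=n-1,\qquad \iota(\Gamma_i,\bar b)=n+1 .
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 2: consecutive edges.}
For each $i$, choose a direction $a_i$ with the most arcs in $\Gamma_i$, so that $a_{i+N}=\Psi a_i$. It has at least six arcs, and a bypass alters at most three. So $a_i$ is large in $\Gamma_{i+1}$, and $\sigma_{i+1}(a_i)=\sigma_i(a_i)$.

Call $i$ a \emph{switch} if $a_i\neq a_{i-1}$. At a switch, $\Gamma_i$ lies on the edge spanned by $a_{i-1}$ and $a_i$. Since $\Psi$ fixes no rational direction, every period contains a switch. Let $i<j$ be consecutive switches, with edges $x\to y$ and $x'\to y'$. These edges share a vertex. Use primes for the data of $\Gamma_j$. By \eqref{eq:barrier} and \eqref{eq:counts},
\[
x',y'\in I^+\cup\{x\}\qquad\text{and}\qquad x,y\in I'^-\cup\{y'\}.
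\]

Suppose the unoriented edges agree. Then $b'=b$, since $b'=\bar b$ would give $\iota(\Gamma_j,\bar b)<\iota(\Gamma_i,\bar b)$, contrary to \eqref{eq:barrier}. So the orientations agree too.

Suppose the edges differ. The shared vertex cannot be $x$, because the only neighbor of $x$ in $I^+$ is $y$. Symmetrically, it cannot be $y'$. So $y=x'$, and $y'\in I^+$. The neighbors of $y$ are linearly ordered, and $I^+$ is the complement of the closed interval spanned by the three consecutive neighbors $b,x,\bar b$. It follows that $I'^+\subsetneq I^+$.

\medskip\noindent\emph{Step 3: there is one edge per period.}
By Step 2, the distinct edges which occur at switches form a path
\[
\cdots\to x_{m-1}\to x_m\to x_{m+1}\to\cdots
\]
in the Farey graph, and the intervals $I_m^+$ of the edges $x_m\to x_{m+1}$ are strictly nested. The map $\Psi$ shifts this path forward by some number $\ell\geq1$ of edges.

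The two ends of the path converge to the two fixed points of $\Psi$. So the path contains an endpoint $x_m$ of the Farey edge from $(1,0)$ to $(0,1)$. Each of these two endpoints is a neighbor of its image under $\Psi$. Thus $x_{m+\ell}$ is a neighbor of $x_m$ lying in $I_m^+$, and so it equals $x_{m+1}$. If $\ell\geq2$, then $x_{m+\ell}$ lies in $I_{m+1}^+$, which does not contain $x_{m+1}$. Hence $\ell=1$.

The directions $a_i$ walk along the path, and $\sigma_i(a_i)$ changes only at switches. Crossing an edge changes it by $\pm1$, and crossing the same edge backward undoes the change. In one period the walk advances by one edge, so $\sigma_N(a_N)-\sigma_0(a_0)=\pm1$. Comparing with \eqref{eq:shift} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:thicken}]
By Lemma \ref{lem:adjacent}, we have $n=|k|p\pm2$. By Lemma \ref{lem:n3}, we have $k\neq0$. For large $p$, this gives $n\geq18$ and $2\leq|2k|\leq n-2$, which contradicts Lemma \ref{lem:heavy}.
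\end{proof}

\section{The contact structure on the complement}
\label{sec:normal}

In this section, $\xi$ is universally tight, $p$ is large, and $V$ is a core torus with two dividing curves of slope $1$. Every fiber has exactly one dividing arc. Since $\Delta(r,1)=(p\mp1)/2\geq2$, Lemma \ref{lem:bad} applies.

\subsection{Essential Arcs}

\begin{lemma}\label{lem:essential}
The dividing arc of every fiber is boundary-parallel.
\end{lemma}

\begin{proof}
Suppose some fiber has an essential arc. Its closed dividing curves are parallel to the arc, and there is an odd number of them. If there are at least three, then \eqref{eq:imbalance} and {\bf (M)} remove two, and the arc remains essential. So there is a \emph{simple} fiber, whose dividing set is one essential arc and one closed curve.

Capping off the boundary turns a simple fiber into a torus with two dividing curves. So the usual rule for tori \cite{Honda1} applies. If the fiber has direction $a$, and we attach a bypass from above along a straight curve $c$, then the new fiber is simple. Its direction is the last neighbor of $a$ on the clockwise way from $a$ to $c$.

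\medskip\noindent\emph{Step 1: normalizing the direction.}
Let $J\subset\R P^1$ be the open interval running clockwise from the repelling point of $\Psi$ to the attracting point $u$. The map $\Psi$ moves points of $J$ clockwise. Call a direction \emph{central} if it is an endpoint of a Farey edge separating the two fixed points. The central directions form the $\Psi$-orbits of $(1,0)$ and $(0,1)$, and one of these two orbits lies in $J$.

Start with a simple fiber of direction $a$. Choose a central $f\in J$ which lies on the clockwise way from $a$ to $u$. If $c\in J$ is close enough to $u$, then \eqref{eq:imbalance} holds for every simple fiber with direction in the interval $[a,f]$. Attach bypasses along $c$ until the direction first reaches or passes $f$. This takes finitely many steps, since $|a\wedge c|$ decreases at each one. A Farey edge with both ends in $J$ cannot jump over the central direction $f$, so we stop at a central direction in $J$.

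Applying a deck transformation, we get a simple fiber $\Sigma_0$ whose direction $f$ is one fixed central element of $J$. Fix a neighbor $c^+$ of $\Psi f$ which is slightly clockwise of it. By {\bf (I)}, the fiber $\Sigma_0$ has a bypass from above along $c^+$. This bypass lies in $H$, and it changes the direction to $\Psi f$. In the same way, there is a bypass from below along a fixed curve $c^-$, which changes the direction to $\Psi^{-1}f$.

\medskip\noindent\emph{Step 2: one of the two middle points lies on the arc.}
Suppose instead that both lie on the closed curve. Let $W$ be the annulus obtained by cutting $\Sigma_0$ along its dividing arc. Both attaching arcs cross $W$ from one side to the other. The universal cover of $W$ is a strip, which is divided lengthwise into a bad strip and a good strip.

The two bypasses come from opposite sides, so their halves in the bad strip have opposite capped sides. Choose disjoint lifts of the two attaching arcs, a bounded distance apart, whose capped sides in the bad strip face each other. By Lemma \ref{lem:long}(1), the part of the strip containing them embeds in $\tY$, with its corners on distinct tubes.

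The degree of the projection to the base circle gives a homomorphism $\pi_1Y\to\Z/p$. It shows that the two sides of a lift of $\Sigma_0$ face different components of the preimage of the interior of $H$. So the two lifted bypasses are disjoint. Attaching both produces a bad disk region, which contradicts Lemma \ref{lem:bad}.

\medskip\noindent\emph{Step 3: an overtwisted disk.}
Assume that the bypass from above has its middle point on the arc. The other case is the same argument upside down. Let $\Sigma'$ be the fiber obtained by attaching this bypass, and let $\Sigma_1$ be the top of $H$. Both have direction $\Psi f$.

Lift one endpoint of the arc of $\Sigma_0$ to the universal cover of $\partial\Sigma$, and follow it upward along the dividing curves of $\partial V$. On each of our three fibers, straighten the arc, allowing its endpoints to slide. This moves the chosen endpoint to some angle in $\R$. Let $\theta$ be this angle on $\Sigma_0$, and let $\epsilon\in(0,\pi)$ be the clockwise angle from $f$ to $\Psi f$.

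The new arc on $\Sigma'$ starts along the old one, turns right, and crosses the strip between two consecutive lines of lattice points of direction $f$. So the angle on $\Sigma'$ is $\theta-\epsilon$. The fiber $\Sigma_1$ is the image of $\Sigma_0$ under the deck transformation, and the dividing curves of $\partial V$ have class $(1,1)$. So the angle on $\Sigma_1$ is $\theta-\epsilon+\pi$.

Thus, after straightening, the handlebody between $\Sigma'$ and $\Sigma_1$ has the same dividing set on its top and bottom, and the dividing curves on its side spiral counterclockwise through the angle $\pi$ as they rise. By {\bf (E)}, rounding each of the two edges adds a clockwise turn through $\pi/2$. So after rounding, the dividing curves on the side are vertical.

Take an arc in $\Sigma$ which is parallel to the dividing arc and disjoint from the dividing set. The vertical disk over it has non-separating boundary which misses the rounded dividing set. Legendrian realization of this boundary gives an overtwisted disk, a contradiction.
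\end{proof}

\subsection{Closed Dividing Curves}

\begin{lemma}\label{lem:closed}
Some fiber has no closed dividing curves.
\end{lemma}

\begin{proof}
Choose a fiber with as few closed dividing curves as possible. We call such a fiber \emph{minimal}.

We first show that a minimal fiber has no non-peripheral closed curves. There is an even number of these, and if there are any, then \eqref{eq:imbalance} gives a bypass which meets only such curves. If there are at least four, then {\bf (M)} contradicts minimality. If there are two, then one half of the attaching arc crosses the annulus between them, and the other half lies in a pair of pants. The third boundary component of this pair of pants contains a peripheral dividing curve or the dividing arc. By {\bf (R)}, we may reroute the second half to end there, and {\bf (M)} again contradicts minimality.

So the closed curves are parallel to the boundary. Call them $c_1,\dots,c_j$, numbered from the boundary inward, and suppose $j\geq1$. Give $H$ a product structure in which the dividing curves of $\partial V$ are vertical. Then its top and bottom have the same dividing set.

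Choose two arcs which cut $\Sigma$ into a disk, each ending in the corner outside the half-disk cut off by the dividing arc. Let $D\subset H$ be the vertical disk over either one, made convex with Legendrian boundary. Its boundary crosses the dividing set of $\partial H$ in $2j$ points on the top, $2j$ points on the bottom, and one point on each side.

Suppose an outermost dividing arc of $D$ encloses one of the top or bottom points. By {\bf (S)}, we may slide the resulting attaching arc off the side of $H$, and so get a bypass for the fiber. If it meets three different components, then {\bf (M)} contradicts minimality. Otherwise, one of its halves runs from $c_j$ to itself along a non-separating arc in the punctured torus bounded by $c_j$. The new dividing set then has the same number of components, and one of them is a non-separating closed curve. By Lemma \ref{lem:essential}, the new fiber is minimal. This contradicts the first part of the proof.

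So the dividing arcs on both disks run from top to bottom. Cutting along the two disks leaves a ball. By Eliashberg's uniqueness theorem \cite{Eliashberg} and Giroux flexibility, $H$ is therefore the region between two sections of an $\R$-invariant contact structure $u\,dt+\beta$ on $\Sigma\times\R$, whose dividing set is $\{u=0\}$.

The vertical lines over $c_1$ are Legendrian. So the annulus over $c_1$ closes up to a torus $T$, parallel to $\partial V$, whose characteristic foliation is the suspension of a circle diffeomorphism. Using the invariant neighborhood of the fiber, we may insert an arbitrarily long invariant piece $\Sigma\times[0,L]$ into $H$. In this piece, push $T$ slightly into $\{u>0\}$ or $\{u<0\}$. Its leaves then wind around $c_1$ at a definite rate, in one sense or the other.

By continuity, we can give the return map any prescribed real translation number. In particular, we can arrange that $T$ has a closed leaf of slope $r$. This leaf bounds a meridian disk of the solid torus enclosed by $T$, and it has Thurston--Bennequin invariant $0$. This contradicts tightness, so $j=0$.
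\end{proof}

\subsection{The Standard Model}
\label{ssec:model}

The area form $\omega$ of $\R^2/\Z^2$ extends to $\Sigma$, if we use the coordinates $(|z|^2/2,\theta)$ near the boundary. The map $\Phi$ is a diffeomorphism of $\Sigma$ which preserves $\omega$.

Choose a primitive $\lambda$ of $\omega$ which is positive on $\partial\Sigma$. Note that the boundary orientation of $\partial\Sigma$ is clockwise about the origin. Since $\Phi^*-1$ is invertible on $H^1(\Sigma;\R)$, we may add to $\lambda$ a closed form which vanishes near the boundary, so that
\[
\Phi^*\lambda-\lambda=d\tau
\]
for some function $\tau$. Add a large constant to $\tau$, making it positive. The form $dt+\lambda$ on $\Sigma\times\R$ is invariant under $(z,t)\mapsto(\Phi z,t-\tau(z))$. After we reparametrize the flow lines, it descends to a contact form $\alpha$ on $X$ whose Reeb orbits are the flow lines. This form does not depend on $p$.

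\begin{proposition}\label{prop:model}
Let $\xi$ be a universally tight contact structure on $Y$, with $p$ large. After an isotopy, and possibly a change of co-orientation, $\xi$ restricts to $\ker\alpha$ on $X$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:thicken} and Lemmas \ref{lem:essential} and \ref{lem:closed}, there is a core torus $V$ of slope $1$ with a fiber $\Sigma^+$ whose dividing set is a single boundary-parallel arc. Co-orient $\xi$ so that the region containing the genus is positive.

Regard $\Sigma^+$ as $\Sigma$ together with a collar which contains the dividing arc. By Giroux flexibility, we may assume that the characteristic foliation of $\Sigma^+$ is a fixed foliation $\mathcal F$ which equals $\ker\lambda$ on $\Sigma$. The top of $H$ is glued to the bottom by a fixed diffeomorphism $\psi$, which equals $\Phi$ on $\Sigma$ and preserves the dividing arc.

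Extend $dt+\lambda$ to an $\R$-invariant contact form on $\Sigma^+\times\R$ which induces $\mathcal F$ on $\{t=0\}$. The graph of $\tau$ over $\Sigma$ has foliation $\Phi^*\ker\lambda$. By Giroux flexibility, supported in the collar, this graph extends to a section over $\Sigma^+$ with foliation $\psi^*\mathcal F$. If the constant added to $\tau$ is large enough, then this section lies above $\{t=0\}$.

The region between the two sections is a tight handlebody with the same boundary data as $H$. After rounding, the dividing set of $\partial H$ is a single curve, and there are two disks which cut $H$ into a ball, each meeting this curve twice. So the tight structure on $H$ is unique up to isotopy rel boundary. Hence $H$ contains the set $\{(z,t):z\in\Sigma,\ 0\leq t\leq\tau(z)\}$. This set glues up to a copy of $(X,\ker\alpha)$ which is the complement of a collar in $Y-\operatorname{int}V$.
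\end{proof}

\section{Overtwisted disks in the universal cover}
\label{sec:disks}

\begin{proposition}\label{prop:disk}
For large $p$, every contact structure on $Y_{\pm1/p}$ which restricts to $\ker\alpha$ on $X$ is overtwisted in the universal cover.
\end{proposition}

Our plan is to construct an embedded disk in $\tY$, bounded by a knot which is transverse to the flow. We then deform this knot to a Legendrian one, keeping it transverse to the flow. The flow determines a framing throughout the deformation, and at the end this is the contact framing.

Use positively oriented eigencoordinates $(x,y)$ on $\R^2$, in which $-\Psi$ is $\operatorname{diag}(\nu^{-1},\nu)$ with $\nu>1$. We describe subsets of $\tX$ by their images in the intermediate cover $\widehat{\R}^2\times\R$, where $\widehat{\R}^2$ is the plane blown up at the lattice points. For a lattice point $v$, we write $P_v$ for the relevant boundary plane over it. The element $(k,n)$ of the stabilizer of $P_v$ raises height by $n$. On the plane, it acts about $v$ by $\operatorname{diag}(\nu^{-n},\nu^n)$ followed by a rotation through $k\pi$. Let $d=(0,2)$.

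Fix a small $\eta>0$, and let
\[
b(h)=\eta\,(-\nu^{-h},\nu^{h}).
\]
The function $|xy|$ is bounded away from zero on the non-zero lattice vectors. So the segments from $v$ to $v\pm b(h)$ contain no other lattice points. The element $(k,n)$ carries the point $(v+b(h),h)$ to $(v+(-1)^kb(h+n),h+n)$. As $h$ increases, $v\pm b(h)$ moves clockwise about $v$.

\subsection{The Disks}

In each case we define a surface $S\subset\tX$ which does not depend on $p$.

\medskip\noindent\emph{The case $r=-1/p$.}
Let $a(h)$ be a path which stays close to the axes through $v$ and moves strictly clockwise about $v$. We ask that it equal $v+b(h)$ for $h\ll0$, then cross the first quadrant, and then equal $v-b(h)$ for $h\gg0$.

Let $S$ be the strip which meets height $h$ in the segment from $v$ to $a(h)$. Its boundary consists of the curve $A=\{(a(h),h)\}$ and a curve in $P_v$. The element $\mu_{P_v}=(-1,p)$ carries the segment at height $-p/2$ to the segment at height $p/2$. Gluing these two segments turns $S\cap\{|h|\leq p/2\}$ into an annulus. One of its boundary components has slope $r$ on $\partial X$.

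\medskip\noindent\emph{The case $r=1/p$.}
Choose lattice points $v$ and $w$, with $w-v$ in the first quadrant, which are opposite corners of a rectangle that has sides parallel to the axes and contains no other lattice point. For example, minimize $x+y$ over the lattice vectors in the first quadrant. After rescaling and translating the coordinates, we may assume that $v=(-1,-1)$ and $w=(1,1)$. The map $z\mapsto-z$ preserves the lattice.

Let $a(h)$ be a path in the quadrant $Q=\{x<-1,\ y>1\}$, with both coordinates strictly increasing, such that
\[
a(h)=w+b(h)\ \text{ for }h\ll0,\qquad a(h)=v+b(h)\ \text{ for }h\gg0 .
\]
Since $\eta$ is small, we may take this path to be as close as we like to $\partial Q$, with $a(0)$ close to $(-1,1)$. Define $S$ by its horizontal slices:
\begin{itemize}
\item at height $h<0$, the segments from $w$ to $a(h)$ and from $v$ to $-a(h)$;
\item at height $0$, the quadrilateral with vertices $v,\ -a(0),\ w,\ a(0)$;
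\item at height $h>0$, the segments from $v$ to $a(h)$ and from $w$ to $-a(h)$.
\end{itemize}
These slices contain no lattice points besides $v$ and $w$. After smoothing, $S$ is an embedded disk with four ends and one saddle. Its boundary consists of the two curves $A=\{(a(h),h)\}$ and $A'=\{(-a(h),h)\}$, a curve in $P_v$, and a curve in $P_w$.

The curve in $P_v$ rises through the fourth quadrant, crosses the first quadrant at height $0$, and continues upward in the second. So it turns counterclockwise. Since $-a(h)=v-b(h)$ for $h\ll0$, the element $\mu_{P_v}=(1,p)$ carries the segment at $v$ of height $-p/2$ to the one of height $p/2$. The same holds at $w$, by symmetry.

Gluing these two pairs of segments turns $S\cap\{|h|\leq p/2\}$ into a connected surface of Euler characteristic $-1$. It has three boundary components: two curves of slope $r$, and one curve made from $A$ and $A'$. So it is a pair of pants.

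\begin{lemma}\label{lem:unknot}
In both cases, for large $p$, the part of $A$ or of $A\cup A'$ with $|h|\leq p/2$ maps to an unknot $K_0\subset\tY$. This knot is transverse to the flow, and the framing given by the flow is the Seifert framing.
\end{lemma}

\begin{proof}
The ends of $S$ are periodic, so $S$ lies within a bounded distance of $P_v$, or of $P_v\cup P_w$. By Lemma \ref{lem:long}(2), the only identifications which $q$ makes on $S\cap\{|h|\leq p/2\}$ are the gluings above. So the annulus or pair of pants is embedded in $\tY$. Its boundary curves of slope $r$ are meridians of distinct tubes. Capping them with meridian disks gives an embedded disk bounded by $K_0$.

The curve $A$ is monotone in height, so we may identify its normal bundle with the horizontal plane. The flow direction then becomes $-a'(h)$. The direction into $S$ points toward $v$, toward $w$, or into the quadrilateral, and it always lies strictly to the right of $a'(h)$. So the two normal fields are nowhere parallel. The same is true along $A'$. Both fields are preserved by the gluings, so they define the same framing.
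\end{proof}

\subsection{Making the Boundary Legendrian}

Every path in $\widehat{\R}^2$ has Legendrian lifts, along which $dt=-\lambda$, and any two of these differ by the Reeb flow. A \emph{finger move} pushes part of a path across an embedded disk which contains no lattice points. By Stokes' theorem,
\begin{equation}\label{eq:area}
\begin{gathered}
\text{a finger move to the left, across a disk of area $s$,}\\
\text{raises the endpoint of a Legendrian lift by Reeb time $s$.}
\end{gathered}
\end{equation}
Any open sector of the plane has room for finger moves of arbitrarily large area, since the lattice is discrete.

\begin{lemma}\label{lem:periodic}
Let $\eta$ be small. By a $d$-invariant family of disjoint finger moves to the left, the curve $v+b(h)$ can be changed, within its quadrant, into an embedded curve which has a $d$-invariant Legendrian lift.
\end{lemma}

\begin{proof}
Consider first the arc of the circle over $v$ which runs clockwise from the direction of $b(0)$ to that of $b(2)$. The form $\lambda$ is positive along it, so a Legendrian lift descends. On the other hand, $d$ raises height by $2$. So the lift ends below the $d$-translate of its starting point, by a Reeb time $D_0>0$ which is independent of $\eta$.

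Now replace this arc by the arc $v+b([0,2])$. The two radial segments joining the ends of these arcs are related by $d$. By Stokes' theorem, the shortfall becomes $D_0$ minus the area of the wedge between the two arcs. This is still positive when $\eta$ is small.

Make a finger move outward from $v$, which is to the left, inside the sector spanned by $b(0)$ and $b(2)$, with area exactly equal to the shortfall. Repeat it in every $d$-translate of the sector. By \eqref{eq:area}, the Legendrian lift is then $d$-invariant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:disk}]
Let $L$ be the Legendrian line given by Lemma \ref{lem:periodic}. Each end of $A$ or $A'$ lies on a translate of the line $\{(v+b(h),h)\}$ by a deck transformation, and we associate to it the corresponding translate of $L$. The stabilizer of this line is generated by $d$, so the translate is well defined. In particular, whenever $\mu_{P_v}$ or $\mu_{P_w}$ matches two ends, it also matches their translates of $L$.

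Modify the path $a$ by making the finger moves of Lemma \ref{lem:periodic} in all sufficiently distant periods of both its ends. The result is an embedded path. When $r=1/p$ it still lies in $Q$, because distant fingers are thin, far out, and close to the axes.

Take the Legendrian lift of this path which agrees with the associated translate of $L$ at the lower end. At the upper end, it differs from the associated translate of $L$ by some Reeb time. By \eqref{eq:area}, omitting one periodic finger lowers the upper end by a fixed positive amount, while one extra finger in the middle raises it by any amount we like. So after finitely many such changes, the discrepancy is zero.

We have obtained a Legendrian curve $A_1$ which agrees with translates of $L$ at both ends. When $r=1/p$, we obtain $A_1'$ from $A'$ in the same way, working over the quadrant $-Q$.

Grow the fingers gradually, and interpolate the heights along the flow lines, in the same periodic way on all the ends. This gives an isotopy $A_s$, or $A_s\cup A_s'$, for $s\in[0,1]$. Each curve in the isotopy projects to an embedded path in the plane, so it is embedded and transverse to the flow. The whole isotopy is independent of $p$, and it stays within a bounded distance of $P_v$, or of $P_v\cup P_w$.

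Now take $p$ large, and truncate these curves at the parameter values $\pm p/2$. Near the truncation points, each upper end and the $\mu$-translate of the matching lower end are complementary parts of one embedded periodic line. By Lemma \ref{lem:long}(2), the map $q$ makes no identifications except at the endpoints. So the truncated curves map to an isotopy of knots $K_s\subset\tY$, all transverse to the flow.

By Lemma \ref{lem:unknot}, the final knot $K_1$ is an unknot whose flow framing is the Seifert framing. It is also Legendrian, and the flow is transverse to $\ker\alpha$, so the flow framing is the contact framing. A Legendrian unknot with Thurston--Bennequin invariant $0$ can exist only in an overtwisted manifold \cite{Eliashberg}.
\end{proof}

\subsection{Proofs of the Main Results}
\label{ssec:proofs}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:precise}]
For large $p$, the manifold $M_p$ is hyperbolic by Lemma \ref{lem:long}. We have $|\det(\Phi-1)|=5$, and the filling slope meets the null-homologous slope $p$ times. So $|H_1(M_p;\Z)|=5p$. In particular, the manifolds $M_p$ are distinct, and every contact structure on them is co-orientable.

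A contact structure of either sign on $M_p$ is a positive contact structure on $Y_{1/p}$ or $Y_{-1/p}$. Propositions \ref{prop:model} and \ref{prop:disk} show that it is not universally tight. Since $\pi_1M_p$ is residually finite, an overtwisted disk in the universal cover embeds in some finite cover.

It remains to exhibit tight structures. The fibration of $X$ gives an open book on $Y_1$ with monodromy $(D_aD_b)^3D_aD_b^{-1}$. Its fractional Dehn twist coefficient is $1/2$, and the supported contact structure has non-zero Heegaard Floer invariant \cite{Baldwin}.

Conway proved that if a fibered knot of genus $g$ supports a contact structure with non-zero invariant, then inadmissible transverse surgery on it with any coefficient greater than $2g-1$ again has non-zero invariant \cite{Conway}. The manifold $Y_r$ is obtained from $Y_1$ by surgery on the binding with coefficient $2/(1-r)$. This exceeds $1$ for $r=\pm1/p$, so both $Y_{1/p}$ and $Y_{-1/p}$ carry positive tight contact structures.
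\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:openbook}]
The fibration of $X$ makes $Y_{1/p}$ a rational open book, which supports a contact structure \cite{BEV}. Pass to the unbranched cyclic cover given by the homomorphism $\pi_1Y_{1/p}\to\Z/p$. The rational open book lifts to an honest open book with monodromy $(D_aD_b)^3(D_aD_b^{-1})^p$, and this supports the lifted contact structure. That structure is tight by \cite{Baldwin}. Its universal cover is the universal cover of $Y_{1/p}$, which is overtwisted by Theorem \ref{thm:precise}.
\end{proof}

\end{document}
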